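\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nlc}{Nlc}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainth}[theorem]{Main Theorem}
\newtheorem{indth}[theorem]{Inductive Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rlemma}[theorem]{Rounding Lemma}
\newtheorem{alemma}[theorem]{Approximation Lemma}
\newtheorem{glemma}[theorem]{Geography Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
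\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{BOUNDEDNESS OF RATIONALLY CONNECTED FOURFOLDS WITH NEF
ANTI-LOG CANONICAL DIVISOR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the McKernan--Prokhorov conjecture in dimension four, with no
restriction on the coefficients of the boundary: rationally connected
fourfolds $X$ with an $\ep$-lc pair $(X,B)$ such that $-(K_X+B)$ is nef
form a bounded family. This was known up to isomorphism in codimension
one. In higher dimensions we reduce the conjecture to the existence of
minimal models and of anticanonical minimal models.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{int}

We work over $\mathbb C$ and use the terminology of \cite{KM,BCHM}.
We write $a(E,X,B)$ for the \emph{log} discrepancy of a prime divisor
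$E$ over $X$. Throughout, $0<\ep\le 1$.

\begin{example}
\label{halphen}
Let $X$ be the blow-up of $\mathbb P^2$ in nine points of a smooth
cubic, and let $C\sim -K_X$ be the transform of the cubic. Then $-K_X$
is nef. If $\OO_C(C)$ has finite order $m$, then $|mC|$ is an elliptic
pencil. Two general members $F_1,F_2$ give a $\frac12$-lc pair $(X,B)$
with $B=(F_1+F_2)/2m$ and $K_X+B\sim_\Q0$. On the other hand,
$|-lK_X|=\{lC\}$ for $0<l<m$. Hence every klt Calabi--Yau pair on $X$
has index at least $m$.

These surfaces lie in one family, but a very general member of the
family carries no klt Calabi--Yau pair at all. Thus a bound on the
singularities does not bound the index, and a Calabi--Yau boundary need
not spread out over a family.
\end{example}

\begin{example}
On the ruled surface $\mathbb F_k$, $k\ge2$, let $B$ be the negative
section with coefficient $1-2/k$. Then $-(K+B)$ is nef, the pair is
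$(2/k)$-lc, and the surfaces are unbounded. Projective K3 surfaces are
unbounded too. So both $\ep$ and rational connectedness are needed
below.
\end{example}

\begin{conjecture}[McKernan--Prokhorov \cite{MP}]
\label{conj}
Fix $n$ and $\ep$. The rationally connected normal projective varieties
$X$ of dimension $n$ which have an $\R$-boundary $B$ such that $(X,B)$
is $\ep$-lc and $-(K_X+B)$ is nef form a bounded family.
\end{conjecture}

In \cite{MP} the nonzero coefficients of $B$ are also required to be at
least $\ep$. We follow \cite{B4} and drop this requirement. For the
induction we enlarge the class, using the generalized pairs of
\cite{BZ}.

\begin{definition}
A \emph{g-complement} of a normal projective variety $X$ consists of a
$\Q$-divisor $B\ge0$ on $X$ and a nef $\Q$-divisor $M_V$ on a
resolution $\mu\colon V\to X$, such that $K_X+B+M\sim_\Q0$ for
$M=\mu_*M_V$. Write
\[
K_V+B_V+M_V=\mu^*(K_X+B+M),\qquad a(E,X,B+M)=a(E,V,B_V).
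\]
The g-complement is \emph{klt}, respectively \emph{$\ep$-lc}, if all
these numbers are positive, respectively at least $\ep$. Let
$\CC(n,\ep)$ be the class of rationally connected varieties of
dimension $n$ which have an $\ep$-lc g-complement. No bound on
denominators is imposed.

For a pseudo-effective $\R$-Cartier divisor $L$, an ample divisor $H$
and a prime divisor $E$ over $X$, put
\[
\sigma_E(L)=\lim_{\lambda\to0^+}
\inf\{\mult_EG\mid 0\le G\sim_\R L+\lambda H\}.
\]
Let $N_\sigma(L)=\sum\sigma_E(L)E$, summed over the prime divisors on
$X$. We use the properties of these invariants from
\cite[Chapter III]{N}. We consider the following form of the potential
klt condition of \cite{CP}:
\begin{description}
\item[(PK)] $X$ is projective, $\Q$-factorial and klt, $-K_X$ is
pseudo-effective, and there is $\delta>0$ with
$(1+\delta)\sigma_E(-K_X)\le a(E,X)$ for all $E$ over $X$.
\end{description}
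We also name two statements about a dimension $d$:
\begin{description}
\item[(AC)$_d$] every rationally connected $d$-fold satisfying (PK) has
a klt g-complement;
\item[(MM)$_d$] every smooth $d$-fold which is projective over a
quasi-projective base, with relatively pseudo-effective canonical
class, has a relative minimal model.
\end{description}
\end{definition}

\begin{mainth}
\label{main}
For $n\le4$ the class $\CC(n,\ep)$ is bounded, and
Conjecture~\ref{conj} holds. The same is true for any $n$ provided that
{\rm(AC)$_d$} holds for $d\le n$ and {\rm(MM)$_d$} holds for $d<n$.
\end{mainth}

\begin{corollary}
The fourfolds $X$ of Conjecture~\ref{conj} have finitely many
homeomorphism types. When $K_X$ is $\Q$-Cartier, its Cartier index is
bounded in terms of $\ep$. If the nonzero coefficients of $B$ are at
least $\ep$, then the pairs $(X,B)$ are log bounded.
\end{corollary}

\begin{proof}
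A bounded family has finitely many topological types. For the index see
Theorem~\ref{birkar1}(ii) below. The last statement follows from
$B\cdot H^3\le-K_X\cdot H^3$ for a very ample $H$ of bounded degree.
\end{proof}

\begin{remark}
For surfaces the conjecture is due to Alexeev \cite{A}, and when
$-(K_X+B)$ is also big it is Birkar's theorem \cite{B2}. Boundedness
\emph{up to isomorphism in codimension one} was proved in dimension
three by Birkar, Di Cerbo and Svaldi \cite{BDS}, for Calabi--Yau pairs
of fixed index by Han and Jiang \cite{HJ}, and in general by Birkar
\cite{B4}.

The closest result on boundedness itself is due to Fulin Xu
\cite[Theorems 1.4 and 1.5]{X2}. Assuming good minimal models up to
dimension $n$, he bounds the rationally connected klt pairs of
dimension $n$ with $K_X+B\sim_\Q0$ and with coefficients in a fixed
DCC set of rational numbers. His proof goes through the cone
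conjecture. By Example~\ref{halphen}, the varieties of
Conjecture~\ref{conj} need not carry such a pair. Our proof uses
neither abundance nor the cone conjecture.
\end{remark}

\begin{remark}
We do not prove the conjecture for $n\ge5$. Statement (MM)$_d$ is
classical for $d\le4$ \cite[Theorem 5-1-15]{KMM}, and good minimal
models in all dimensions have been announced in \cite{O}; we do not use
that announcement. Statement (AC)$_d$ holds for $X$ as soon as $-K_X$
has a minimal model. It concerns one variety at a time and contains no
uniformity. We prove it only for $d\le4$.
\end{remark}

The following properties will be used often.

\begin{lemma}
\label{basic}
Let $B+M$ be an $\ep$-lc g-complement of $X$.
\begin{enumerate}
\item[\rm(i)] Let $X\bir Y$ be a birational map of normal projective
varieties which extracts only divisors with $a(E,X,B+M)\le1$. Then $Y$
has a g-complement with the same log discrepancies.
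\item[\rm(ii)] If $N$ is nef and big and $\ep'<\ep$, there is an
$\ep'$-lc pair $(X,\Delta)$ with $K_X+\Delta\sim_\R N$ and
$a(E,X,\Delta)\le a(E,X,B+M)$ for all $E$. If $N$ is a $\Q$-divisor, we
may take $\Delta$ rational and $K_X+\Delta\sim_\Q N$.
\item[\rm(iii)] Any finite set of exceptional divisors with
$a(E,X,B+M)\le1$ is the set of exceptional divisors of a projective
birational morphism $Y\to X$ with $Y$ $\Q$-factorial.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), push $B_V$ and $M_V$ down from a common resolution. For (ii),
write $M_V+\mu^*N$ as an ample divisor plus a very small effective one,
take a general representative of the ample part, add both parts to
$B_V$, and push down. Part (iii) follows from (ii) and
\cite[Corollary 1.4.3]{BCHM}.
\end{proof}

The plan is as follows. We prove by induction on $n$ that every ample
divisor $A$ on $X\in\CC(n,\ep)$ is a positive combination of nef
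Cartier divisors whose sum has bounded volume. The $K_X$-MMP with
scaling of $A$ gives a bounded small modification of $X$, on which $A$
lies in a cone spanned by divisors of bounded degree
(Section~\ref{ind}). The main difficulty is that one generator of this
cone is $-K$, which need not be effective. To divide the cone into
chambers uniformly, we construct a g-complement on the generic fibre of
the bounded family (Sections~\ref{flips} and \ref{fam}). We then carry
the chambers back to the special fibres by a gap theorem for nef
thresholds (Section~\ref{nef}).

\section{Anticanonical flips}
\label{flips}

\begin{theorem}
\label{ac}
A variety of dimension at most $4$ which satisfies {\rm(PK)} has a klt
g-complement.
\end{theorem}

We need two lemmas. The first uses simultaneous approximation of
coefficients, as in the construction of complements in
\cite[Example 1.11]{Sh}.

\begin{rlemma}
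\label{round}
Let $(X,B)$ be a projective $\ep$-lc pair such that the $\R$-divisor
$-(K_X+B)$ is nef. Then there is a $\Q$-boundary $B'$ such that
$(X,B')$ is $(\ep/2)$-lc and $-(K_X+B')$ is nef. In particular, $X$ has
an $(\ep/2)$-lc g-complement.
\end{rlemma}

\begin{proof}
Put $n=\dim X$ and $P=-(K_X+B)$. Consider the lattice of pairs $(q,C)$,
where $q\in\mathbb Z$, $C$ is an integral divisor supported on
$\Supp B$, and $qK_X+C$ is Cartier. Its real span contains $(1,B)$. By
Dirichlet's theorem it has elements with $q\ge1$ and $qB-C$ arbitrarily
small. Choose one such that $B'=C/q$ and
$\Theta=B+(2n+1)(qB-C)$ are $(\ep/2)$-lc boundaries. For the Cartier
divisor $L=-(qK_X+C)$ we have
\[
K_X+\Theta=(2n+1)L-\bigl(1+(2n+1)q\bigr)P.
\]
If $L$ is negative on an extremal ray, then so is $K_X+\Theta$. The ray
then contains a curve $\Gamma$ with
\[
-2n\le(K_X+\Theta)\cdot\Gamma\le(2n+1)L\cdot\Gamma\le-(2n+1),
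\]
which is absurd. So $L$ is nef, and we take $M=L/q$.
\end{proof}

The second lemma collects properties of the diminished multiplier
ideals of Hacon and Lehmann; see \cite{Le}. They were applied to the
termination of flips in \cite{Ki}.

\begin{alemma}
\label{approx}
\leavevmode
\begin{enumerate}
\item[\rm(i)] Let $V$ be smooth projective of dimension $n$, $H$ very
ample, $L$ pseudo-effective, and $k>0$ an integer with $kL$ Cartier.
There is an ideal $\JJ_k$ such that
$\OO_V(kL+K_V+(n+1)H)\otimes\JJ_k$ is globally generated and, for all
$E$,
\[
k\sigma_E(L)-a(E,V)\le\ord_E\JJ_k\le k\sigma_E(L).
\]
\item[\rm(ii)] Let $(Y,B)$ be a projective klt pair, $L$ a
pseudo-effective and $H$ an ample $\R$-Cartier divisor, and $\tau>0$.
There is $0\le G\sim_\R L+H$ with
$\mult_EG\le\sigma_E(L)+\tau\,a(E,Y,B)$ for all $E$.
\end{enumerate}
\end{alemma}

\begin{proof}
(i) The ideals $\JJ(\|kL+\lambda H\|)$, for rational $0<\lambda<1$,
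decrease as $\lambda\to0$. By Nadel vanishing and Mumford regularity,
each becomes globally generated after the stated twist. So they
correspond to subspaces of one finite-dimensional space, and they
stabilize to an ideal $\JJ_k$. For a big $\Q$-divisor $D$ we have
\[
\sigma_E(D)-a(E,V)\le\ord_E\JJ(\|D\|)\le\sigma_E(D),
\]
by the definition and by subadditivity \cite[Chapter 11]{La}. Now let
$\lambda\to0$.

(ii) Let $\mu\colon V\to Y$ be a log resolution. As $(Y,B)$ is klt, the
ratio $a(E,V)/a(E,Y,B)$ is bounded. Write $\mu^*H\sim_\R H_1+F$ with
$H_1$ ample and $F\ge0$ very small. Choose a $\Q$-divisor $L_1$ such
that $L_1-\mu^*L$ and $H_2=\mu^*L+H_1-L_1$ are ample. Apply (i) to
$L_1$ with $k$ large and divisible, and denote the twist by $kL_1+A$.
The divisor $G_k$ of a general section lying in $\JJ_k$ satisfies
$\mult_EG_k\le k\sigma_E(L)+a(E,V)$ for all $E$, by Bertini's theorem
on a log resolution of $\JJ_k$. Add to $G_k/k+F$ a general
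representative of the ample class $H_2-A/k$ with very small
coefficients. The sum is the pullback of the required $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ac}: Terminal model]
Put $\alpha(E)=a(E,X)-\sigma_E(-K_X)$. By (PK),
$\sigma_E(-K_X)\le\alpha(E)/\delta$ and
$a(E,X)\le(1+1/\delta)\alpha(E)$. Apply Lemma~\ref{approx}(i) to the
pullback of $-K_X$ on a fixed resolution. Let $\mu\colon V\to X$ be a
higher log resolution with $\JJ_k\OO_V=\OO_V(-F)$, and put
$K_V+\Delta=\mu^*K_X+F/k$. For any $\tau>0$, a large $k$ gives
\begin{equation}
\label{close}
\alpha(E)\le a(E,V,\Delta)\le(1+\tau)\alpha(E)
\quad\text{for all }E.
\end{equation}
We may always replace $V$ by a higher model. Let $\Sigma=\sum F_j$ be a
simple normal crossing divisor containing $\Supp\Delta$ and the
exceptional locus of $\mu$. Then
\begin{equation}
\label{snc}
a(E,V,\Delta)=a(E,V,\Sigma)+\sum_j(\mult_EF_j)\,a(F_j,V,\Delta).
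\end{equation}
The first term is a non-negative integer. Call $E$ \emph{toroidal} if
it is zero. Such an $E$ is determined by its centre and the numbers
$\mult_EF_j$. Hence only finitely many toroidal divisors have
$a(E,V,\Delta)$ below a given bound.

Taking $\tau=1$, we see that $\alpha$ has a lower bound
$\alpha_0\in(0,1]$. Next take $\tau=\alpha_0/2$. By (\ref{snc}), a
non-toroidal divisor which is exceptional over $X$ has
$a(E,V,\Delta)\ge1+\alpha_0$. So all but finitely many exceptional
divisors have $\alpha(E)\ge(1+\alpha_0)/(1+\alpha_0/2)$. It follows
that the set $\mathcal E$ of exceptional divisors with $\alpha(E)\le1$
is finite, and that there is $\eta>0$ with $\alpha(E)\ge1+\eta$ for all
other exceptional divisors.

Lemma~\ref{approx}(ii) gives $G\sim_\R-K_X+\lambda H$ such that
$(X,(1+\delta/2)G)$ is klt. For small $\lambda$, every $E\in\mathcal E$
has $(1+\delta/2)\mult_EG\ge\sigma_E(-K_X)$, and so has log discrepancy
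at most $1$ for this pair. By \cite[Corollary 1.4.3]{BCHM} there is a
$\Q$-factorial model $\pi\colon Y\to X$ which extracts exactly
$\mathcal E$. Put
\[
B=\sum_{E\subset Y}(1-\alpha(E))E,\qquad
P=-(K_Y+B)=\pi^*(-K_X)-N_\sigma(\pi^*(-K_X)).
\]
Then $B$ is an $\R$-boundary, with nonzero coefficients $b_j<1$. The
divisor $P$ is pseudo-effective, $N_\sigma(P)=0$, and
\begin{equation}
\label{pot}
a(E,Y,B)=\alpha(E)+\sigma_E(P),\qquad
\sigma_E(P)\le\alpha(E)/\delta.
\end{equation}
In particular, every divisor exceptional over $Y$ has
$a(E,Y,B)\ge1+\eta$, and $Y$ is terminal.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ac}: Flips]
Suppose that $P$ is not nef. By (\ref{pot}) and
Lemma~\ref{approx}(ii), there is a klt pair $(Y,B+(1+\delta/2)G)$ with
$G\sim_\R P+\lambda H$, where $H$ is now ample on $Y$. Its log
canonical class is $(\delta/2)P+(1+\delta/2)\lambda H$, which is not
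nef for small $\lambda$. A negative extremal ray is $P$-negative. Its
contraction is small, because $P$ is pseudo-effective and
$N_\sigma(P)=0$. The flip exists by \cite{BCHM}. It lowers $a(E,Y,B)$
and $\sigma_E(P)$ by the same non-negative amount, so (\ref{pot}) is
preserved.

We obtain a sequence $Y=Y_0\bir Y_1\bir\cdots$ of $P$-flips of
$\Q$-factorial terminal varieties. The numbers $a_i(E)=a(E,Y_i,B_i)$
are non-increasing and at least $\alpha(E)$. They drop strictly when
the centre of $E$ on $Y_{i+1}$ lies in the flipped locus. If the
sequence stops, then $-(K_{Y_i}+B_i)$ is nef, and Lemmas~\ref{round}
and \ref{basic}(i) give the theorem.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ac}: Termination]
We follow the scheme of \cite[Theorem 5-1-15]{KMM}, although here the
discrepancies move in the opposite direction.

Suppose that the flipped locus in $Y_{i+1}$ has a component of
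codimension $2$. The variety $Y_{i+1}$ is smooth at its generic point.
The divisor $E$ obtained by blowing it up satisfies
\[
a_i(E)>a_{i+1}(E)\in
\Lambda:=\Bigl\{2-\sum m_jb_j\ \Big|\ m_j\in\mathbb Z_{\ge0}\Bigr\}
\cap(1,2].
\]
The set $\Lambda$ is finite, so each $E$ arises in this way finitely
often. Moreover,
\begin{equation}
\label{between}
\alpha(E)\le x<a_0(E)\quad\text{for some }x\in\Lambda.
\end{equation}
We claim that only finitely many $E$ satisfy (\ref{between}).

The numbers $l+\sum m_j(1-b_j)$ with $l,m_j\in\mathbb Z_{\ge0}$ form a
closed discrete set. Choose $0<\tau<\eta/2$ such that none of them lies
in an interval $(x,x+2\tau]$ with $x\in\Lambda$. Take $(V,\Delta)$ as
in (\ref{close}), with $V$ dominating $Y$ and $\Sigma$ containing the
transform of $B$. If $E$ satisfies (\ref{between}), then
$a(E,V,\Delta)\le x+2\tau$.

Assume first that $V\to Y$ is an isomorphism at the generic point of
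the centre of $E$. Near that point $\Delta\le B$, by (\ref{close}).
Hence $x<a_0(E)\le x+2\tau$. But $(Y,B)$ is log smooth there, so
$a_0(E)$ has the form $l+\sum m_j(1-b_j)$. This contradicts the choice
of $\tau$.

As $Y$ is $\Q$-factorial, the centre of $E$ therefore lies in some
$F_j$ which is exceptional over $Y$, and $a(F_j,V,\Delta)\ge1+\eta$. If
$E$ were not toroidal, (\ref{snc}) would give
$a(E,V,\Delta)\ge2+\eta>x+2\tau$. So $E$ is toroidal, and the claim
follows.

Thus, after finitely many steps, all flipped loci have codimension at
least $3$. This ends the proof for $\dim X\le3$. For $\dim X=4$ the
flipped loci are then curves, and each flipping locus contains a
surface \cite[Lemma 5-1-17]{KMM}. Such a flip lowers the dimension of
the subspace of $H_4(Y_i,\Q)$ spanned by algebraic cycles. Hence the
sequence is finite.
\end{proof}

Only the last paragraph used $\dim X\le4$.

\section{Nef thresholds}
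\label{nef}

A divisor which is nef on the generic fibre of a family is nef on very
general fibres. We need nefness on a prescribed countable set of
fibres. The following gap theorem provides it.

\begin{theorem}
\label{gap}
For all $n,d$ there is $\lambda_*>0$ with the following property. Let
$X$ be a normal projective $n$-fold with a klt g-complement. Let $H$ be
very ample with $H^n\le d$, and let $L$ be a Cartier divisor with
$H\pm L$ nef. If $L+\lambda_*H$ is nef, then $L$ is nef.
\end{theorem}

The proof cuts down log canonical centres, in the manner of Angehrn and
Siu (see \cite[Section 10.4]{La}), while keeping a contracted curve
inside the centre. We write $\Nklt$ and $\Nlc$ for the non-klt and
non-lc loci. By definition, an lc centre is not contained in $\Nlc$.

\begin{lemma}
\label{adj}
Let $Z$ be normal projective, $\Delta\ge0$ with $K_Z+\Delta$
$\R$-Cartier, $T$ an lc centre with normalization $\nu\colon T^\nu\to
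T$, and $A$ an ample $\R$-divisor on $Z$. There is $\Theta\ge0$ on
$T^\nu$ with $K_{T^\nu}+\Theta\sim_\R\nu^*(K_Z+\Delta+A)$, such that
$\nu(\Nklt(T^\nu,\Theta))$ lies in the union of $\Nlc(Z,\Delta)$ and
the lc centres which do not contain $T$.
\end{lemma}

\begin{proof}
By the adjunction theorem of Fujino and Hashizume
\cite[Theorem 1.1]{FH}, the divisor $\nu^*(K_Z+\Delta)$ is the log
canonical divisor of a generalized pair on $T^\nu$, with effective
boundary, whose non-klt locus maps into that union. Absorb the nef part
and $\nu^*A$ into the boundary as in Lemma~\ref{basic}(ii). This does
not change the non-klt locus.
\end{proof}

\begin{lemma}
\label{length}
Let $g\colon Z\to W$ be a non-finite morphism of projective varieties,
with $Z$ normal of dimension at most $n$. Let $-L$ be a $g$-ample
Cartier divisor. Suppose that $\Delta\ge0$, that
$K_Z+\Delta\equiv_WtL$, and that $\Nklt(Z,\Delta)$ is finite over $W$.
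Then $t\le n+1$.
\end{lemma}

\begin{proof}
For integers $j<t$ and $i>0$, Nadel vanishing gives
$R^ig_*(\JJ(Z,\Delta)\otimes\OO_Z(jL))=0$. The cosupport of the ideal
is finite over $W$, so $R^ig_*\OO_Z(jL)=0$. Let $f\ge1$ be the largest
dimension of a fibre, and let $F$ be a reduced component of a fibre
with $\dim F=f$. Since $R^fg_*$ is right exact, $H^f(F,jL)=0$. By
duality, $H^0(F',K_{F'}-jL)=0$ on a resolution $F'$ of $F$. For $j\ge1$
the dimension of the last space is a polynomial of degree $f$ in $j$,
by Kawamata--Viehweg vanishing. So it is nonzero for some
$1\le j\le f+1$, and $t\le f+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}: Subvarieties of bounded
degree]
Suppose that $L$ is not nef. Let $\lambda\in(0,\lambda_*]$ be the least
number such that $N=L+\lambda H$ is nef; we take $\lambda_*\le1$. Put
\[
L_1=N-\frac{\lambda}{n+2}H.
\]
Let $Z\subseteq X$ be a subvariety of dimension $e\ge1$ with
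$H^e\cdot Z\le d'$. Since $H\pm L$ are nef, the polynomial
$p(x)=(L+xH)^e\cdot Z$ belongs to a finite set of nonzero integral
polynomials, which depends only on $n$ and $d'$. If $\lambda_*$ is
small in terms of $n$ and $d'$, then $p(\lambda)>0$ and
$\lambda p'(\lambda)\le(n+1)p(\lambda)$. This means that
\[
N^e\cdot Z>e\,N^{e-1}\cdot\frac{\lambda H}{n+2}\cdot Z.
\]
By Siu's inequality \cite[Theorem 2.2.15]{La}, $L_1|_Z$ is big.

In particular, $N$ is big on $X$. By Lemma~\ref{basic}(ii) and the base
point free theorem, $N$ defines a birational contraction
$g\colon X\to W$. It is not an isomorphism, because $N$ is not ample.
Call a curve \emph{vertical} if it maps to a point of $W$. Intersecting
with a vertical curve shows that $\lambda$ is rational. We have
$-L\equiv_W\lambda H$ and $L_1\equiv_WL/(n+2)$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}: Descent]
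Consider a pair $(Z,\Delta)$, where $Z$ is the normalization of a
subvariety of $X$ and $\Delta\ge0$, and an integer $r$, such that
\begin{enumerate}
\item[(a)] $Z$ contains a vertical curve, but $\Nklt(Z,\Delta)$ does
not;
\item[(b)] $K_Z+\Delta\equiv_WtL$ with $t>-1$;
\item[(c)] $H^{\dim Z}\cdot Z\le r$, and $rH-(K_Z+\Delta)$ is ample.
\end{enumerate}
By Lemma~\ref{basic}(ii), applied to a very small multiple of $H$, such
a pair exists with $Z=X$ and $r=d$. We show that if $\lambda_*$ is
small in terms of $n$ and $r$, there is another such pair of smaller
dimension, with a new $r$ which depends only on $n$ and the old $r$.
After at most $n$ steps this contradicts (a), and the theorem follows.

By the first part of the proof, there is $0\le G\sim_\Q L_1|_Z$. Put
$\Delta_c=\Delta+cG$. As long as $\Nklt(Z,\Delta_c)$ contains no
vertical curve, Lemma~\ref{length} gives $t+c/(n+2)\le n+1$. So there
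is a least $c$ for which it contains one, and $0<c\le(n+2)^2$. Fix this
$c$. The locus $\Nlc(Z,\Delta_c)$ lies in $\Nklt(Z,\Delta_{c'})$ for
some $c'<c$, so it contains no vertical curve. Hence some lc centre of
$(Z,\Delta_c)$ contains a vertical curve. Let $T$ be minimal among such
centres.

We first bound the degree of $T$. Put $r'=r+2(n+2)^2$. As $2H-L_1$ is
nef, $r'H-(K_Z+\Delta_c)$ is ample. Take an effective Cartier divisor
$D$ which contains $T$ and contains no lc centre strictly larger than
$T$. By (a), the pair $(Z,\Delta)$ is klt at the generic point of $T$.
Therefore, for $0<\eta'\ll\eta\ll1$, the centre $T$ is an irreducible
component of $\Nklt(Z,\Delta_{c-\eta'}+\eta D)$. The multiplier ideal
of this pair, twisted by $(r'+n)H$, is globally generated by Nadel
vanishing and Mumford regularity. B\'ezout's theorem gives
$H^{\dim T}\cdot T\le(r'+n)^nr$.

Now apply Lemma~\ref{adj} to $(Z,\Delta_c)$ and $T$, with $A$ a very
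small multiple of $H$. The pair $(T^\nu,\Theta)$ satisfies (b), and it
satisfies (c) with $(r'+n)^nr$ in place of $r$. Suppose that its
non-klt locus contains a vertical curve, with image $C\subseteq T$.
Then $C\not\subseteq\Nlc(Z,\Delta_c)$, so $C$ lies in an lc centre $T'$
with $T\not\subseteq T'$. Outside the non-lc locus, $T\cap T'$ is a
union of lc centres \cite[Theorem 9.1]{Fu}. So $C$ lies in an lc centre
strictly smaller than $T$. This contradicts the choice of $T$, and (a)
holds.
\end{proof}

\section{Chambers in families}
\label{fam}

\begin{definition}
A $\Q$-Cartier divisor $A$ on a projective $n$-fold is
\emph{$v$-decomposable} if $A\equiv\sum_{i=1}^lc_iN_i$, where
$l\le v$, the $c_i$ are positive rational numbers, the $N_i$ are nef
Cartier divisors, and $(\sum N_i)^n\le v$.
\end{definition}

\begin{proposition}
\label{family}
Assume {\rm(AC)$_n$} and {\rm(MM)$_{n-1}$}. Let $X_m\in\CC(n,\ep)$ be a
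sequence of $\Q$-factorial varieties with very ample divisors $H_m$.
Let $D_{m,1},\dots,D_{m,k}$ be integral divisors on $X_m$, each of
which is effective or is nef and Cartier. Suppose that $H_m^n$ and
$D_{m,j}\cdot H_m^{n-1}$ are bounded. Put $D_{m,0}=-K_{X_m}$ and
$D_m(a)=\sum_{j=0}^ka_jD_{m,j}$.

Then there is $v$ such that the following holds for infinitely many
$m$. If $X_m\bir X$ is a small $\Q$-factorial projective modification,
$a\in\Q_{\ge0}^{k+1}$, and the transform of $D_m(a)$ on $X$ is nef,
then this transform is $v$-decomposable.
\end{proposition}

We use two results of Birkar.

\begin{theorem}
\label{birkar1}
\leavevmode
\begin{enumerate}
\item[\rm(i)] {\rm\cite[Theorem 1.8]{B2}} Given $n,d,\ep$, there is
$t>0$ as follows. Let $(X,\Delta)$ be a projective $\Q$-factorial
$\ep$-lc pair of dimension $n$, $A$ very ample with $A^n\le d$, and
$G\ge0$. If $A-\Delta$ and $A-G$ are pseudo-effective, then
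$(X,\Delta+tG)$ is lc.
\item[\rm(ii)] {\rm\cite[Lemma 2.24]{B1}} Let $X$ be klt and let
$D\ge0$ be an integral $\Q$-Cartier divisor, with $(X,\Supp D)$ in a
fixed bounded family. Then the Cartier indices of $K_X$ and $D$ are
bounded.
\end{enumerate}
\end{theorem}

We also need the geography of log models of Shokurov and Choi
\cite{SC}, for generalized pairs (cf.\ \cite[Appendix A]{X1}). We
recall the argument for the form that we use.

\begin{glemma}
\label{geo}
Assume {\rm(MM)$_{n-1}$}. Let $X$ be a rationally connected
$\Q$-factorial $n$-fold with a klt g-complement $B+M$. Let $D_0=-K_X$,
let $D_1,\dots,D_k$ be $\Q$-divisors, each effective or nef, and put
$D(a)=\sum a_jD_j$. Then $\R_{\ge0}^{k+1}$ is a finite union of
rational polyhedral cones $\Pi$ with the following property. There is a
birational contraction $X\bir W$ to a $\Q$-factorial projective variety
such that, for all $a\in\Pi$, the transform $D(a)_W$ is nef and
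$p^*D(a)\ge q^*D(a)_W$ on a common resolution
$X\xleftarrow{p}V\xrightarrow{q}W$.
\end{glemma}

\begin{proof}
We have $D_0\equiv B+M$. Restrict $a$ to a small simplex
$\sum a_j=\text{const}$. Adding $D(a)$ to $B+M$ gives generalized klt
pairs with pseudo-effective log canonical class $D(a)$. Their nef parts
are non-negative combinations of nef Cartier divisors. By
\cite[Theorems A and C]{TX}, under (MM)$_{n-1}$ every pseudo-effective
generalized pair of this kind on a uniruled $n$-fold has an MMP which
ends with a minimal model. By \cite[Section 3]{HL}, negative extremal
rays of such pairs have length at most $2n$, and nefness cuts out a
rational polytope from any rational polytope of such pairs.

We show, by induction on the dimension, that each polytope in the
simplex is a finite union of polytopes on which all the functions
$\sigma_E(D(a))$ are affine. By compactness we may work near a point
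$a_0$. Let $X\bir W_0$ be a $D(a_0)$-MMP ending with a minimal model.
It is also $D(a)$-negative for $a$ near $a_0$. Passing to $W_0$ changes
the $\sigma_E$ by linear functions, so we may assume that
$D(a_0)\equiv\sum r_iN_i$, with $r_i>0$ and $N_i$ nef Cartier. Fix $x$
with all $xr_i>2n$. By the bound on lengths, a $(D(a)+xD(a_0))$-MMP is
trivial on each $N_i$. So, in a smaller polytope around $a_0$, the
$\sigma_E$ are affine along the segments from $a_0$. Apply the
induction hypothesis to the faces of this polytope which do not contain
$a_0$.

Take one of the resulting polytopes, and let $W$ be a minimal model for
a point in its relative interior. The function
\[
\sigma_E(D(a))-\mult_E\bigl(p^*D(a)-q^*D(a)_W\bigr)
\]
is affine and non-negative on the polytope, and vanishes at that point.
So it vanishes identically. Hence $p^*D(a)\ge q^*D(a)_W$ and all
$\sigma_E(D(a)_W)$ vanish, so $D(a)_W$ is nef. Finally, the set of all
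$a$ with these two properties is a rational polytope, by the result of
\cite{HL} quoted above.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}: The generic fibre]
If $D_{m,j}$ is nef Cartier, then $D_{m,j}+(n+1)H_m$ is free, by
Lemma~\ref{basic}(ii), vanishing and Mumford regularity. So each
$D_{m,j}$ with $j\ge1$ may be taken to be a difference of effective
divisors of bounded degree. After passing to a subsequence, the $X_m$
and $D_{m,j}$ are the fibres, at points $s_m$, of a projective family
$\mathcal X\to S$ with divisors $\mathcal D_j$. We choose $S$
irreducible, and such that every non-empty open subset contains $s_m$
for almost all $m$. We may then shrink $S$ and replace it by finite
covers.

In this way we make $S$ smooth and obtain a simultaneous log resolution
$\mu\colon\mathcal V\to\mathcal X$. By Theorem~\ref{birkar1}(ii), one
integer $I$ makes all $ID_{m,j}$ Cartier, for $0\le j\le k$. Over an
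open subset of $S$, the sheaves $\OO(IK_{\mathcal X})$ and
$\OO(I\mathcal D_j)$ restrict to the corresponding reflexive sheaves on
the fibres. So we may assume that they are invertible.

Let $\bar X$ be the geometric generic fibre; its ground field is
isomorphic to $\mathbb C$. It is klt and rationally connected. It is
$\Q$-factorial, since a small $\Q$-factorialization spreads out and is
an isomorphism over the points $s_m$. For $j\ge1$, the divisor
$\mathcal D_j$ is effective or nef on $\bar X$.

We check (PK) for $\bar X$, starting with the fibre $X_m$ and its
g-complement $B+M$. On a resolution, the pullback of $B+M\equiv-K$ is
the nef part plus an effective divisor. This gives
\[
a(E,X_m)-\sigma_E(-K)\ge a(E,X_m,B+M).
\]
Take an $(\ep/2)$-lc boundary $\Delta\sim_\Q-K+H_m$ from
Lemma~\ref{basic}(ii). Since $K+(n+1)H_m$ is pseudo-effective,
Theorem~\ref{birkar1}(i) applies, with $A=(n+2)H_m$, to every
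$0\le G\sim_\R-K+\lambda H_m$ with $0<\lambda\le1$. Hence
$a(E,X_m,B+M)\ge t\sigma_E(-K)$, and
\begin{equation}
\label{uniform}
(1+t)\sigma_E(-K_{X_m})\le a(E,X_m)
\end{equation}
for all $E$, with $t>0$ independent of $m$.

Put $L=\mu^*(-K_{\mathcal X})$ and
$A=K_{\mathcal V}+(n+1)H_{\mathcal V}$, where $H_{\mathcal V}$ is
relatively very ample and $A$ is relatively ample. Fix a multiple $l$
of $I$, and let $\mathfrak b_l$ be the relative base ideal of $lL+A$.
For almost all $m$ it restricts to the base ideal on the fibre over
$s_m$. On that fibre, Lemma~\ref{approx}(i) and (\ref{uniform}) show
that it is nonzero and that
\[
(1+t)\ord_E\mathfrak b_l\le l\,a(E,X_m)\quad\text{for all }E.
\]
These inequalities can be tested on a log resolution of
$\mathfrak b_l$, which spreads out. So they hold on $\bar X$. Letting
$l\to\infty$, we get (PK) for $\bar X$ with $\delta=t$. By (AC)$_n$,
the variety $\bar X$ has a klt g-complement.
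\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}: The special fibres]
Apply Lemma~\ref{geo} to $\bar X$, and spread the finitely many models
$W$ out over $S$. After shrinking $S$, each $X_m\bir W_m$ is a
birational contraction to a normal variety, and
$p^*D_m(a)\ge q^*D_m(a)_{W_m}$ for $a$ in the corresponding cone $\Pi$.
Choose integral generators $u$ of $\Pi$ for which the transform $L_u$
of $\mathcal D(u)$ is Cartier on the family of the $W$.

Choose a relatively very ample $H_W$ with all $H_W\pm L_u$ relatively
ample, and take $\lambda_*$ from Theorem~\ref{gap}. The divisor
$L_u+\lambda_*H_W$ is ample on the generic fibre, hence on $W_m$ for
almost all $m$. By Lemma~\ref{basic}(i), $W_m$ has a klt g-complement.
So $L_u$ is nef on $W_m$ for almost all $m$, by Theorem~\ref{gap}. Fix
such an $m$.

Let $X$ and $a$ be as in the statement. Write $a=\sum c_iu_i$, where
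the $u_i$ are some of the generators of one cone $\Pi$ and
$c_i\in\Q_{>0}$. Let $N_i$ be the transform of $D_m(u_i)$ on $X$. On a
common resolution $X\xleftarrow{r}V\xrightarrow{q}W_m$, write
\[
r^*N_i=q^*L_{u_i}+F_i.
\]
The $F_i$ are $q$-exceptional. Since $X_m\bir X$ is small,
$r_*F_i\ge0$. Since $-F_i$ is $r$-nef, the negativity lemma gives
$F_i\ge0$. On the other hand, $\sum c_iN_i$ is nef. So $\sum c_iF_i$ is
$q$-nef and $q$-exceptional, hence $\le0$. Therefore all $F_i$ vanish,
and each $N_i$ is nef with Cartier pullback to $V$.

It follows that $N_i$ is Cartier. Indeed, take $r$ to be a log
resolution, and run the MMP over $X$ for $K_V$ plus the exceptional
divisors with coefficient slightly less than $1$. As $X$ is
$\Q$-factorial and klt, this MMP ends with $X$. Each step is trivial on
the pullback of $N_i$, so that divisor stays Cartier
\cite[Theorem 3.7(4)]{KM}.

Finally, the number of the $N_i$ and the number
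$(\sum N_i)^n=(\sum L_{u_i})^n$ take finitely many values, which do not
depend on $m$, $X$ or $a$.
\end{proof}

\section{Nef decompositions}
\label{ind}

\begin{indth}
\label{indth}
Assume {\rm(AC)$_d$} for $d\le n$ and {\rm(MM)$_d$} for $d<n$. There is
$v=v(n,\ep)$ such that every nef and big $\Q$-Cartier $\Q$-divisor $A$
on every $X\in\CC(n,\ep)$ is $v$-decomposable.
\end{indth}

\begin{corollary}
\label{bdd}
Under the same assumptions, let $A$ be ample, and let
$A\equiv\sum c_iN_i$ be such a decomposition. Then a multiple of
$\sum N_i$, depending only on $n$, is very ample. In particular,
$\CC(n,\ep)$ is bounded.
\end{corollary}

\begin{proof}
The Cartier divisor $N=\sum N_i$ is ample, because $cN-A$ is nef for
large $c$. By Lemma~\ref{basic}(ii) there is a klt pair with
$K_X+\Delta\sim_\Q N/2$. Now apply Koll\'ar's effective base point
freeness and very ampleness \cite[Theorem 1.1, Lemma 1.2]{Ko}.
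\end{proof}

As in \cite{BDS,B4,X2}, the induction passes through Fano type
fibrations. It relies on the following theorems of Birkar.

\begin{theorem}
\label{birkar2}
Let $(X,\Delta)$ be a projective $\ep$-lc $\Q$-pair of dimension $n$.
Let $f\colon X\to Z$ be a contraction such that
$K_X+\Delta\sim_\Q f^*L$ and $-K_X$ is big over $Z$.
\begin{enumerate}
\item[\rm(i)] {\rm\cite[Theorem 1.1]{B4}} The generalized pair on $Z$
given by the canonical bundle formula is $\delta$-lc, where $\delta>0$
depends only on $n$ and $\ep$.
\item[\rm(ii)] {\rm\cite[Theorem 1.3]{B3}} Suppose that $H_Z$ is very
ample, $H_Z^{\dim Z}\le d$, and $H_Z-L$ is ample. If $F$ is a reduced
divisor with $F/2\le\Delta$, then $(X,F)$ belongs to a log bounded
family which depends only on $n,d,\ep$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the Inductive Theorem: Reduction]
We use induction on $n$; the case $n=0$ is trivial. Below, ``bounded''
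means bounded in terms of $n$ and $\ep$.

We may replace $X$ by a model $Y\to X$ as in Lemma~\ref{basic}(iii),
and $A$ by its pullback. Indeed, the terms $N_i$ of a decomposition on
$Y$ are numerically trivial over $X$. They descend to Cartier divisors
by Lemma~\ref{basic}(ii) and the relative base point free theorem.

So let $X$ be $\Q$-factorial. If $K_X$ is pseudo-effective, then
$K_X\equiv0$, because $-K_X\equiv B+M$ is pseudo-effective too. Since
$X$ is uniruled, it is then not canonical, and we extract a divisor
with $a(E,X)<1$. Thus we may assume that $K_X$ is not pseudo-effective.

Let $\tau>0$ be the least number for which $K_X+\tau A$ is
pseudo-effective. The divisor $\tau A$ is equivalent to a big klt
boundary. By \cite{BCHM}, $\tau$ is rational and $K_X+\tau A$ has a
$\Q$-factorial good minimal model $\varphi\colon X\bir X'$. So there
are a contraction $f\colon X'\to Z$ and an ample $\Q$-divisor $A_Z$
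with
\[
K_{X'}+\tau A'\sim_\Q f^*A_Z,\qquad A'=\varphi_*A.
\]
As $K_X+\tau A$ is not big, $\dim Z<n$. We denote the induced
g-complement of $X'$ again by $B+M$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of the Inductive Theorem: The base]
The divisor $-K_{X'}+f^*A_Z\sim_\Q\tau A'$ is big. Write it as
$H_0+G$, with $H_0$ ample and $G\ge0$. For small rational $\eta>0$,
absorb the nef part of $(1-\eta)(B+M)+\eta G$ together with
$\eta H_0$, as in Lemma~\ref{basic}(ii). We obtain $(\ep/2)$-lc
$\Q$-pairs $(X',\Delta_\eta)$ with
\begin{gather*}
K_{X'}+\Delta_\eta\sim_\Q\eta f^*A_Z,\\
a(E,X',\Delta_\eta)\le(1-\eta)\,a(E,X',B+M)+\eta\,a(E,X').
\end{gather*}

By the canonical bundle formula for generalized pairs
\cite[Theorem 1.4]{Fi}, $B+M$ induces a g-complement of $Z$. Its log
discrepancy at a prime divisor $D$ over $Z$ is the minimum of
$a(E,X',B+M)/\mult_Ef^*D$, taken over the divisors $E$ dominating $D$.
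Apply Theorem~\ref{birkar2}(i) to $\Delta_\eta$ and let $\eta\to0$. We
find that each of these ratios is at least a number $\delta\in(0,1]$
which depends only on $n$ and $\ep$. So $Z\in\CC(\dim Z,\delta)$.

By induction, $A_Z\equiv\sum c_iN_i$, with a bounded number of nef
Cartier divisors $N_i$. By Corollary~\ref{bdd} for $Z$, a bounded
multiple $H_Z$ of $\sum N_i$ is very ample, and it has bounded degree.
If $Z$ is a point, these divisors are zero.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of the Inductive Theorem: A bounded small
modification]
Take a general $F\in|f^*H_Z|$. For small $\eta$,
Theorem~\ref{birkar2}(ii) applies to $(X',\Delta_\eta+F/2)$. So $X'$
has a very ample divisor $H'$ with $H'^n$ and $F\cdot H'^{n-1}$
bounded. In particular, $cH'-f^*H_Z$ is pseudo-effective for a bounded
$c$.

By Lemma~\ref{basic}(iii), there is a $\Q$-factorial model
$\pi\colon X''\to X'$ which extracts exactly the $\varphi$-exceptional
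divisors $E_j$. Then $X''\bir X$ is small, and $X''\in\CC(n,\ep)$. Take
an $(\ep/2)$-lc boundary $\Delta''$ with
$K_{X''}+\Delta''\sim_\Q\pi^*H'/4$, and a general $F''\in|\pi^*H'|$.
Apply Theorem~\ref{birkar2}(ii) to $(X'',\Delta''+F''/2)$ and the
birational contraction $\pi$. We get a very ample $H$ on $X''$ with
$H^n$ and $\pi^*H'\cdot H^{n-1}$ bounded. Hence the nef Cartier
divisors $\pi^*f^*N_i$ have bounded degree with respect to $H$.

The $E_j$ are bounded as well. To see this, compose $\pi$ with a finite
morphism $X'\to\mathbb P^n$ given by sections of $H'$. The ramification
divisor of the composition is effective and integral, contains every
$E_j$, and is linearly equivalent to $K_{X''}+(n+1)\pi^*H'$. So
$\sum E_j$ has bounded degree.

On $X''$, the transform $A''$ of $A$ satisfies
\begin{equation}
\label{cone}
\tau A''\equiv-K_{X''}+\sum c_i\,\pi^*f^*N_i+\sum e_jE_j,
\qquad c_i,e_j\in\Q_{\ge0}.
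\end{equation}
The number of terms and the degrees of the divisors on the right are
bounded. The coefficients need not be.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Proof of the Inductive Theorem: Conclusion]
If the theorem fails, there is a sequence $(X_m,A_m)$, reduced as
above, in which $A_m$ is not $m$-decomposable. Pass to a subsequence on
which the number of terms in (\ref{cone}) is constant. Apply
Proposition~\ref{family} to the varieties $X''_m$, with the divisors
$\pi^*f^*N_i$ and $E_j$. The variety $X_m$ is a small $\Q$-factorial
modification of $X''_m$, and $A_m$ is nef on it. So one $v$ makes
infinitely many $A_m$ $v$-decomposable. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By the Rounding Lemma~\ref{round}, the varieties of
Conjecture~\ref{conj} belong to $\CC(n,\ep/2)$. So the conditional
statement follows from Corollary~\ref{bdd}. For $n\le4$ its assumptions
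hold: (AC)$_d$ for $d\le4$ follows from Theorem~\ref{ac}, and (MM)$_d$
for $d\le3$ is classical.
\end{proof}

\end{document}
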